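\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K_R}
\newcommand{\E}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Fluid-mesh-shell interaction without self-contact]{Global solutions without self-contact for a 3D moving boundary problem describing fluid-mesh-shell interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider closed elastic shells, possibly supported by a mesh of rods, immersed in a three-dimensional viscous incompressible fluid with the no-slip condition. The displacement is not restricted in size or direction. The shell has a nonlinear Koiter energy which resists complete compression, plus an arbitrarily small tripolar term. It is either massless and purely elastic, or it has mass and structural damping. For all finite energy data we prove that the Navier--Stokes problem has a global weak solution in which the shells never touch themselves, each other, or the container. In the Stokes regime, without the mesh, the problem is globally well posed in the energy space, and the interface is smooth for all positive times. The proofs rest on a distance estimate for an arbitrary stack of sliding and stretching sheets, in which the reciprocal width of each gap is weighted by the material densities of its two walls.
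\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the motion of thin elastic shells inside a three-dimensional container filled with a viscous incompressible fluid. The shells are closed surfaces of any topology. They may be supported by a mesh of curved rods, and they may bend, stretch and fold in every direction. Fluid and structure are coupled along the current position of the shells.

\v Cani\'c, Gali\'c and Muha \cite{CGM} constructed weak solutions for a mesh-supported shell with three displacement components, under two hypotheses on the unknown: the approximate displacements are uniformly Lipschitz, and the fluid domain remains a subgraph. They noted that the first holds for \emph{tripolar} shells, whose energy controls the $H^3$ norm, and they raised the problem of relaxing the second. Later existence theorems with vector displacement \cite{KSS,CMT} are unconditional, but they are local in time or stop at a possible collision. The underlying question is whether the geometry really degenerates.

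We prove that for immersed tripolar shells it does not.
\begin{itemize}
\item For all finite energy data and every square integrable body force, the Navier--Stokes problem has a weak solution on $(0,\infty)$. On every bounded time interval the shells remain uniformly embedded and stay away from the wall (Theorem~\ref{thm:main}).
\item For a massless shell without mesh in a Stokes fluid, the solution is unique, global and smooth for $t>0$, for all finite energy data (Theorem~\ref{thm:stokes}).
\end{itemize}
Neither result requires smallness, symmetry or a graph representation.

Both follow from a distance estimate, Theorem~\ref{thm:dist}. Near a possible contact point the structure is a stack of almost parallel sheets, separated by gaps of widths $h_j$. For a beam moving vertically above a wall, Grandmont and Hillairet \cite{GH} bounded $\int h^{-1}$ by means of a test function with trace $\partial_x^2h$. Three new difficulties arise here.

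First, a tangential velocity $U$ can thin a gap by stretching it. This produces a term $\int h^{-1}\dv U$, which the energy does not control. We use instead the functional
\[
\sum_j\int\frac{\sigma_j\sigma_{j+1}}{h_j}\,dx ,
\]
where $\sigma_j$ is a localized density of material points of the $j$-th sheet. The stretching terms then cancel exactly.

Second, the gaps of a stack carry different weights and interact through the elastic forces. We construct one solenoidal field which produces the derivative of the whole sum, and which is coercive for all three displacement components of every sheet.

Third, without damping the structure velocity lies only in $L^2_tH^{1/2}$. The test field must therefore be smoothed away from each sheet, without disturbing its profile in the gaps.

The estimate is stable under a small violation of the kinematic condition. We can therefore construct solutions by penalizing that condition on the fixed container, with no Arbitrary Lagrangian-Eulerian map.

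The setting differs from that of \cite{CGM}. The shells are closed and have fluid on both sides, the tripolar term is present, the rods are massless and shearable, and a shell with mass is damped. We prove nothing for a pure $H^2$ energy. For the Navier--Stokes problem, contact is excluded for the solutions we construct and for all sufficiently regular ones, but not for every conceivable weak solution.

Immersed closed shells model capsules and cell membranes in flow. In this language, the results say that such a capsule cannot pinch off, or reach another capsule or the wall, in finite time.

\section{Literature Review}

For plates and shells which move in one prescribed direction, weak solutions exist up to a possible contact \cite{CDEG,G08,MC,LR,MS}. Much less is known for vector displacements. Regular solutions were constructed locally in time by Cheng and Shkoller \cite{CS}. The result of \cite{CGM} is conditional. Kampschulte, Schwarzacher and Sperone \cite{KSS} treated a beam in a planar fluid, with an energy that penalizes compression, up to a possible collision. \v Cani\'c, Muha and Tawri \cite{CMT} obtained local-in-time weak solutions for a damped plate in three dimensions.

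For rigid bodies, no-slip prevents head-on collisions of discs and balls with a flat wall \cite{H,HT1}. However, a rigid ball can undergo a grazing collision in finite time \cite{HT2}. Tangential motion is thus a real issue in three dimensions.

The closest works on elastic structures concern a graph which moves vertically above a flat wall. In two dimensions, Grandmont and Hillairet \cite{GH} proved global existence without contact for a damped beam, and Liu \cite{Liu} recently removed the damping. Weak solutions which allow contact were constructed in \cite{CGH}. In three dimensions, Bukal, Kukavica, Li and Muha excluded contact under additional regularity assumptions on the solution \cite{BKLM1}, or under a bound on the initial energy \cite{BKLM2}. The functional $\int h^{-1}$ is the entropy of Bernis and Friedman \cite{BF} for the thin film equation. We take from \cite{GH} the idea of producing its derivative by a test function with a cubic profile across the gap.

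For massless immersed interfaces in Stokes flow, local well-posedness is known for several elastic laws, and global existence is known near equilibria or under geometric restrictions; see \cite{LT,MRS,Li,GKM,TW} in two dimensions and \cite{GHKMZ} in three.

We know of no earlier result which excludes self-contact, or gives global smooth solutions for arbitrary data, for a freely deforming surface in a three-dimensional fluid.

\section{Model description}

\subsection{The fluid}
Let $\Omega\subset\R^3$ be a bounded smooth domain. Let $M$ be a closed oriented Riemannian surface, not necessarily connected, with distance $d$ and Laplacian $\Delta$. The shells are described by an embedding $X(t):M\to\Omega$, and $\Gamma(t)=X(t,M)$. The velocity $u$ and pressure $p$ satisfy
\begin{equation}\label{fluid}
\rho_F(\pt u+u\cdot\nabla u)=\dv\mathbb T+b,\quad \dv u=0\quad\text{in }\Omega\setminus\Gamma(t),\qquad u=0\quad\text{on }\partial\Omega .
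\end{equation}
Here $\mathbb T=-pI+\nabla u+\nabla u^T$, $\rho_F\ge0$, and $b\in L^2_{loc}([0,\infty);L^2(\Omega))$. We set the viscosity, and the coefficient of the tripolar term below, equal to one. Other positive values change only the constants.

Let $V_F$ be the space of solenoidal fields in $H^1_0(\Omega)$, and $H_F$ its closure in $L^2$. These fields are extended by zero to $\R^3$. We write $H^s=H^s(M;\R^3)$, and $\|\cdot\|$ and $(\cdot,\cdot)$ for $L^2$ norms and products.

\subsection{The shell}
Let $\mathcal I\subset H^3$ be the open set of immersions. The elastic energy and its sublevel sets are
\[
E(X)=E_0(X)+E_1(X),\qquad E_0(X)=\frac12\int_M|\nabla\Delta X|^2,\qquad \K=\{X\in\mathcal I:E(X)\le R\}.
\]
\begin{assumption}\label{A1}
The functional $E_1:\mathcal I\to[0,\infty)$ is of class $C^1$. Each set $\K$ is weakly sequentially closed in $H^3$. For $X\in\K$ and all tangent vectors $\tau$,
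\[
|\tau|\le C_R|\nabla X\,\tau|,\qquad \|DE_1(X)\|_{H^{-2}}\le C_R .
\]
\end{assumption}
The main example is the nonlinear Koiter energy with a compression barrier,
\[
E_K(X)=\int_M\mathcal A_1(a_X-\bar a):(a_X-\bar a)+\mathcal A_2(\mathrm{II}_X-\overline{\mathrm{II}}):(\mathrm{II}_X-\overline{\mathrm{II}})+c\,(\det a_X)^{-q}.
\]
Here $a_X$ and $\mathrm{II}_X$ are the fundamental forms of $X$, the barred tensors are smooth reference values, $\mathcal A_1,\mathcal A_2$ are smooth nonnegative elasticity tensors, $c>0$ and $q>2$.

To check Assumption~\ref{A1} we argue as in \cite{HK}. On $\K$, the function $\det a_X$ is bounded in $C^{0,\beta}$ for every $\beta<1$. If $\beta q>2$, a small value at one point makes $\int(\det a_X)^{-q}$ large. Hence $\det a_X\ge c_R>0$. The other properties hold because the integrand is smooth in $\nabla X$ and quadratic in $\nabla^2X$, and $H^3$ embeds compactly in $C^1\cap W^{2,4}$.

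\subsection{The elastic mesh}
Let the regular curves $\pi_i:[0,l_i]\to M$ be the edges of a finite graph. Let $X^{ref}$ be a smooth reference embedding, $t_i$ the unit tangent of $X^{ref}\circ\pi_i$, and $d_i=(X-X^{ref})\circ\pi_i$. Put
\[
E_S(X)=\inf_{w}\sum_i\int_0^{l_i}H_i\dot w_i\cdot\dot w_i+k\,|\dot d_i+t_i\times w_i|^2 ,
\]
where the $H_i$ are positive definite and the infinitesimal rotations $w_i\in H^1(0,l_i)$ are continuous at the vertices. This is the elastic energy of the net in \cite{CGM}, with the constraint $\dot d_i+t_i\times w_i=0$ replaced by a finite stiffness $k$. It is a bounded nonnegative quadratic form in $(\dot d_i)\in L^2$. By the trace theorem, $E_1=E_K+E_S$ satisfies Assumption~\ref{A1}.

\subsection{The fluid-structure coupling}
The velocity is continuous across $\Gamma(t)$, and the kinematic and dynamic conditions are
\begin{equation}\label{coupling}
\pt X=u\circ X,\qquad \rho_S\pt^2X-\gamma\Delta\pt X+DE(X)=(\det a_X)^{1/2}\big((\mathbb T_+-\mathbb T_-)n\big)\circ X ,
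\end{equation}
where the unit normal $n$ points to the side marked $+$.
\begin{assumption}\label{A2}
$\rho_S\ge0$ and $\gamma\ge0$, with $\gamma>0$ if $\rho_S>0$.
\end{assumption}
\noindent\textbf{Main Problem.} Let $X_0\in H^3$ be an embedding of $M$ into $\Omega$, and let $u_0\in H_F$, $X_1\in L^2(M)$. Solve \eqref{fluid} and \eqref{coupling} for all $t>0$, with $X(0)=X_0$, $\rho_Fu(0)=\rho_Fu_0$ and $\rho_S\pt X(0)=\rho_SX_1$.

\section{The energy of the coupled problem}

Let $\E=\frac{\rho_F}2\|u\|^2+\frac{\rho_S}2\|\pt X\|^2+E(X)$, and let $\E_0$ be its value on the data. Testing with $(u,\pt X)$ leads to
\begin{equation}\label{energy}
\E(t)+\int_0^t\|\nabla u\|^2+\gamma\|\nabla\pt X\|^2\le\E_0+\int_0^t(b,u).
\end{equation}
By the Poincar\'e inequality, $\E$ and the total dissipation on $[0,T]$ are then bounded by a number $R=R(T)$. If $b=0$, this number does not depend on $T$.

On $\K$, the gradient $\nabla X$ is bounded in $H^2\subset C^{0,1/2}$ and is uniformly nondegenerate. Hence there is $r_0=r_0(R)>0$ such that
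\begin{equation}\label{locinj}
|X(y)-X(y')|\ge c_R\,d(y,y')\qquad\text{if }d(y,y')\le3r_0 .
\end{equation}
Moreover, $X$ parametrizes a Lipschitz graph on each ball of a fixed radius. So, whether or not $X$ is injective,
\begin{equation}\label{trace}
\|v\circ X\|_{H^{1/2}}\le C_R\|v\|_{H^1(\R^3)},\qquad\|v\circ X\|\le C_R\|v\|_{H^{3/4}(\R^3)} .
\end{equation}

The energy says nothing about distant parts of $M$. For $X\in\K$ with $X(M)\subset\Omega$, we measure their separation by
\[
\delta_X(y)=\min\Big\{\dist(X(y),\partial\Omega),\ \inf_{d(y,y')\ge r_0}|X(y)-X(y')|\Big\},\qquad
\delta(X)=\inf_M\delta_X,\qquad J(X)=\int_M\frac{dy}{\delta_X}.
\]
By \eqref{locinj}, $X$ is an embedding if and only if $\delta(X)>0$. Note that $|\delta_X-\delta_{\tilde X}|\le2\|X-\tilde X\|_{L^\infty}$, and that $J\ge|M|/\operatorname{diam}\Omega$.

\section{Weak solutions}

\begin{defn}\label{def:weak}
Let $\rho_F>0$. A pair $(u,X)$ is a global weak solution if the following hold. For each $T$,
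\[
u\in L^\infty(0,T;H_F)\cap L^2(0,T;V_F),\quad X\in L^\infty(0,T;H^3),\quad(\rho_S+\gamma)\pt X\in L^2(0,T;H^1),
\]
and $E(X)$ is bounded on $[0,T]$. Each $X(t)$ is an embedding into $\Omega$, $X(0)=X_0$, and $\pt X=u\circ X$. For every solenoidal $v\in C_c^\infty([0,\infty)\times\Omega)$, with $\phi=v\circ X$,
\begin{equation}\label{weak}
\begin{split}
\int_0^\infty&-\rho_F(u,\pt v)-\rho_F(u\otimes u,\nabla v)+(\nabla u,\nabla v)-\rho_S(\pt X,\pt\phi)+\gamma(\nabla\pt X,\nabla\phi)\\
&+\langle DE(X),\phi\rangle\,dt=\int_0^\infty(b,v)\,dt+\rho_F(u_0,v(0))+\rho_S(X_1,\phi(0)).
\end{split}
\end{equation}
\end{defn}

We prove the distance estimate in the following class, in which the kinematic condition is not imposed.

\begin{defn}\label{def:relaxed}
Let $\rho_F\ge0$. A relaxed solution of level $R$ on $[0,T]$ is a triple
\[
u\in L^2(0,T;V_F),\qquad X\in L^2(0,T;H^4)\cap H^1(0,T;H^{1/2}),\qquad F\in L^2(0,T;H^{-1/2}),
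\]
with $(\rho_S+\gamma)\pt X\in L^2(0,T;H^1)$, with $X(t)\in\K$ for all $t$ and $\E\le R$ a.e., such that
\begin{gather}
\rho_F\langle\pt u,v\rangle+\rho_F(u\cdot\nabla u,v)+(\nabla u,\nabla v)=(b,v)+\langle F,v\circ X\rangle\qquad\forall v\in V_F,\label{F}\\
\rho_S\pt^2X-\gamma\Delta\pt X+DE(X)=-F\qquad\text{in }H^{-2}.\label{S}
\end{gather}
Its kinematic defect is $s=\pt X-u\circ X$.
\end{defn}

For a relaxed solution, $X\in C([0,T];C^1(M))$, $\rho_F\pt u\in L^{4/3}(0,T;V_F')$ and $\rho_S\pt^2X\in L^2(0,T;H^{-2})$. A classical solution of the Main Problem is a relaxed solution with $s=0$.

\section{Approximate solutions}

We penalize the defect, in the spirit of the penalty immersed boundary method \cite{KP}. The approximate shells are allowed to cross each other and the wall.

\begin{prop}\label{prop:approx}
Let $\rho_F>0$ and $0<\eps\le1$. There is a triple $(u_\eps,X_\eps,F_\eps)$ on $[0,\infty)$ which attains the initial data, has $F_\eps=\eps^{-1}(1-\Delta)^{1/2}s_\eps$, and is a relaxed solution of level $R(T)$ on each $[0,T]$. It satisfies \eqref{energy} for a.e.\ $t$, with $\eps^{-1}\int_0^t\|s_\eps\|_{H^{1/2}}^2$ added on the left.
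\end{prop}

\begin{proof}
Choose solenoidal fields $v_i\in C_c^\infty(\Omega)$ whose span is dense in $V_F$. Seek $u_n$ in the span of $v_1,\dots,v_n$, and $X_n$ in the span of the first $n$ eigenspaces of $\Delta$. Impose the projections of \eqref{F} and \eqref{S} with $F=\eps^{-1}(1-\Delta)^{1/2}(\pt X_n-u_n\circ X_n)$, and with projected data. For large $n$ the initial position lies in $\mathcal I$.

This is a system of ordinary differential equations. If $\rho_S=0$, the penalty term allows us to solve the second equation for $\pt X_n$. Testing with $(u_n,\pt X_n)$ gives the stated energy balance, with equality. By Assumption~\ref{A1} the solution is global. By \eqref{trace}, $\pt X_n$ is bounded in $L^2(0,T;H^{1/2})$, and so $X_n$ is bounded in $L^\infty(0,T;H^3)$.

Now test the second equation with $-\Delta X_n$. The term $DE_0$ gives $\|\Delta^2X_n\|^2$. The inertia gives
\[
\rho_S\frac d{dt}(\pt X_n,-\Delta X_n)-\rho_S\|\nabla\pt X_n\|^2 ,
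\]
whose time integral is bounded by Assumption~\ref{A2}. The remaining terms are at most $C\|X_n\|_{H^4}+C\gamma\|\nabla\pt X_n\|+C_\eps\|s_n\|_{H^{1/2}}$. Hence $X_n$ is bounded in $L^2(0,T;H^4)$, for fixed $\eps$.

By the Aubin--Lions lemma, a subsequence converges in $L^2(0,T;H^3)\cap C([0,T];C^1)$. The functions $(u_n,v_i)$ are equicontinuous in time for each $i$. As for the Navier--Stokes equations, it follows that $u_n$ converges in $L^2(0,T;L^2)$, and hence in $L^2(0,T;H^{3/4})$. By \eqref{trace}, $u_n\circ X_n$ converges to $u_\eps\circ X_\eps$ weakly in $L^2(0,T;H^{1/2})$. Also $DE(X_n)$ converges in $H^{-3}$, boundedly and for a.e.\ $t$. We can thus pass to the limit in every term. The energy inequality follows by lower semicontinuity.
\end{proof}

\section{The geometry near a contact}\label{sec:geom}

Fix $R$. Let $\mathcal C_R$ be the closure in $C^1(M)$ of the set of embeddings into $\Omega$ that belong to $\K$. It is a compact subset of $\K$. Fix $X^*\in\mathcal C_R$, which may have self-contact. We describe all embeddings close to $X^*$.

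\subsection{Boxes and sheets}
By \eqref{locinj}, a point $P\in X^*(M)$ has finitely many preimages $y_1,\dots,y_K$, at mutual distances greater than $3r_0$. The $K$ tangent planes at $P$ coincide, since a transversal intersection would persist under $C^1$ perturbations. If $P\in\partial\Omega$, they are tangent to $\partial\Omega$. Choose Euclidean coordinates $(x,z)\in\R^2\times\R$ centered at $P$ in which this plane is $\{z=0\}$. We write vectors as $a=(a',a_3)$, and $D_r$ for the disc of radius $r$.

Let $\alpha=\alpha(R,K)\le1/4$ be the number fixed in Lemma~\ref{lem:elastic}. For small $r$ there are neighborhoods $O_j$ of $y_j$, of diameter less than $r_0$, with two properties. Each $X^*(O_j)$ is a graph over $D_{5r}$ of slope at most $\alpha/2$. The image of the rest of $M$ misses the closure of $D_{4r}\times(-4r,4r)$.

We call $Q=D_{3r}\times(-3r,3r)$ a \emph{box}, and $D_{r/2}\times(-r/2,r/2)$ its \emph{core}. If $P\in\Omega$, we require $\overline Q\subset\Omega$ and set $j_0=1$. If $P\in\partial\Omega$, we require $\Omega\cap Q=Q\cap\{z>f_0(x)\}$ with $|\nabla f_0|\le\alpha$, and set $j_0=0$. Fix finitely many boxes whose cores cover $X^*(M)$.

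Next, let $\eta>0$ be small, depending on $X^*$ and the boxes. Let $\mathcal U$ be the set of embeddings $X\in\K$ into $\Omega$ with $\|X-X^*\|_{C^1}<\eta$. Finally, fix a smooth map $X^\flat$ with $\|X^\flat-X^*\|_{C^1}<\eta$, and use $y=(X^\flat)'$ as coordinates on each $O_j$.

\medskip\noindent\textbf{Constants.} A constant $C_0$ depends only on $R$ and $K$, and $c_0$ only on $R$. A constant $C_Q$ may also depend on the box, but not on $\eta$ or $X^\flat$. The constants $c$ and $C$ may depend on all these choices. None of them depends on $X\in\mathcal U$.

\medskip
Let $X\in\mathcal U$. In the coordinates on $O_j$, the map $X'$ is within $C_Q\eta$ of the identity in $C^1$. Let $Y_j$ be its inverse on $D_{3r}$, and set
\[
f_j=X_3\circ Y_j,\qquad Z_j=(Y_j,f_j),\qquad \nu_j=(-\nabla f_j,1).
\]
Then $X(M)\cap Q$ is the union of the graphs of the $f_j$, which we call \emph{sheets}. They satisfy $|\nabla f_j|\le\alpha$ and $|f_j|\le r$. The wall, if present, is the sheet $j=0$, with $Y_0=\mathrm{id}$. The sheets are disjoint, so we can number them in increasing order. The order does not change along a continuous path in $\mathcal U$. For $j_0\le j<K$, the \emph{gap} $\{f_j<z<f_{j+1}\}$ has width $h_j=f_{j+1}-f_j>0$.

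Set $N=1+\|X\|_{W^{2,\infty}}$ and $G=1+\|X\|_{H^4}$. By the chain rule and the embedding $H^{3+1/8}\subset W^{2,\infty}$,
\begin{equation}\label{Z}
\|Z_j\|_{H^3}\le C,\qquad\|Z_j\|_{W^{2,\infty}}\le CN,\qquad\|Z_j\|_{H^4}\le CG,\qquad N^8\le CG .
\end{equation}

\subsection{The weighted functional}
Fix $\zeta\in C_c^\infty(D_{3r/2})$ with $0\le\zeta\le1$ and $\zeta=1$ on $D_r$. Define
\begin{equation}\label{defS}
\sigma_j=(\zeta\circ Y_j)\det\nabla Y_j,\qquad \cS_Q=\sum_{j=j_0}^{K-1}\int\frac{\sigma_j\sigma_{j+1}}{h_j}\,dx,\qquad\cS=\sum_Q\cS_Q .
\end{equation}
For small $\eta$, the density $\sigma_j$ is supported in $D_{2r}$ and is at least $1/2$ on $D_{r/2}$.

\begin{lemma}\label{lem:geom}
Let $X\in\mathcal U$, and let $h$ be the width of a gap.
\begin{enumerate}
\item[(a)] $h\ge\delta(X)$, $\ \int_{D_{3r}}h^{-1}\le CJ$, and $J\le C(1+\cS)$.
\item[(b)] $|\nabla h|^2\le CNh$ on $D_{5r/2}$, and $\int_{D_{5r/2}}|\nabla h|^4h^{-2}\le C$.
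\item[(c)] $\delta(X)\ge\exp(-CJ^2)$.
\end{enumerate}
\end{lemma}

Part (b) consists of inequalities of Glaeser and of Lions--Villani type \cite{LV}. Part (c) uses the borderline embedding of Brezis and Wainger \cite{BW}.

\begin{proof}
(a) Points of different sets $O_j$ are at distance at least $r_0$. Hence $h_j\ge\delta_X\circ Y_{j+1}$, which gives the first two claims.

Conversely, each $X(y)=(x,z)$ lies in some core. If $\delta_X(y)<r/2$, the distance $\delta_X(y)$ is attained on another sheet of that box. All slopes are at most $1/4$, so in every case
\begin{equation}\label{deltalow}
\delta_X(y)\ge\tfrac12\min\{r,\ \min_jh_j(x)\}.
\end{equation}
Integrating the reciprocal gives the third claim.

(b) Taylor's formula in the direction of $-\nabla h$ gives $0\le h-\ell|\nabla h|+CN\ell^2$ for $\ell\le r/2$. Take $\ell=c(h/N)^{1/2}$ to obtain the first claim.

Next, let $\vartheta\in C_c^\infty(D_{3r})$ be a cutoff equal to one on $D_{5r/2}$. Then
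\[
\int\vartheta^4\frac{|\nabla h|^4}{h^2}=\int\frac{\dv(\vartheta^4|\nabla h|^2\nabla h)}h\le C\|h\|_{H^2}\Big(\int\vartheta^4\frac{|\nabla h|^4}{h^2}\Big)^{1/2}.
\]

(c) Extend $h$ to $H^3(\R^2)$. Let $x\in D_{r/2}$ and $|a|<r$. By the Cauchy--Schwarz inequality on the Fourier side,
\[
|h(x+a)+h(x-a)-2h(x)|\le C\int\min\{|k|^2|a|^2,1\}\,|\hat h(k)|\,dk\le C|a|^2\log^{1/2}(2+|a|^{-1}).
\]
Since $h(x-a)>0$, we obtain $h(x+a)\le C|a|^2\log^{1/2}(2+|a|^{-1})$ whenever $h(x)^{1/2}<|a|<r$. Integrate $1/h$ over this annulus and use (a). The result is $\log(1/h(x))\le CJ^2$. Now apply \eqref{deltalow}.
\end{proof}

\section{Uniform distance estimate}

For a relaxed solution, set
\[
\mathcal D=1+\|b\|^2+\|\nabla u\|^2+\|\pt X\|_{H^{1/2}}^2+(\rho_S+\gamma)\|\pt X\|_{H^1}^2 .
\]

\begin{theorem}[Distance estimate]\label{thm:dist}
Let $(u,X,F)$ be a relaxed solution of level $R$ on $[0,T]$, such that each $X(t)$ is an embedding into $\Omega$. Then, for $t\le T$,
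\begin{equation}\label{dist}
J(X(t))+\int_0^t\|X\|_{H^4}^2\le C\exp\Big(C\int_0^t\mathcal D\Big)\Big(J(X(0))+\int_0^t\frac{\|s\|}{\delta(X)^2}\Big),
\end{equation}
and $\delta(X(t))\ge\exp(-CJ(X(t))^2)$. The constant $C\geq 1$ depends only on $R$, $\Omega$, $M$, $E$ and the physical parameters.
\end{theorem}

Until Section~\ref{sec:end} we work on a time interval on which $X(t)$ stays in one set $\mathcal U$.

\subsection{Construction of the test functions}
Fix a box. Let $W_j=(\pt X)\circ Y_j$ for $j\geq 1$, and $W_0=0$. Differentiating the definitions gives
\begin{equation}\label{kin}
\pt Y_j=-(W_j'\cdot\nabla)Y_j,\qquad\pt f_j=W_j\cdot\nu_j,\qquad\pt\sigma_j+\dv(\sigma_jW_j')=0 .
\end{equation}
The last equation holds because $\sigma_j\,dx$ is the image of the fixed measure $\zeta(y)\,dy$ under $X'(t)$. Since $H^2(\R^2)$ multiplies $H^\beta$ for $|\beta|\le1$, we have
\begin{equation}\label{Zt}
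\|\pt Z_j\|_{H^\beta}\le C\|\pt X\|_{H^\beta},\qquad\beta=\tfrac12,\,1 .
\end{equation}

On each sheet we prescribe a flux $\Psi_j$ and a horizontal velocity $V_j$, both with values in $\R^2$. Let $\Psi_0=0$ in a wall box, and $\Psi_1=\zeta^2\nabla f_1$ in an interior box. Define
\begin{equation}\label{data}
\begin{gathered}
B_j=|\nu_j|^2(I+\nabla f_j\otimes\nabla f_j),\qquad A_j=\sigma_j\sigma_{j+1}B_j^{-1}\nabla h_j,\\
\Psi_{j+1}=\Psi_j+A_j,\qquad V_j=-\zeta^2\Delta_xY_j .
\end{gathered}
\end{equation}
These functions are supported in $D_{2r}$, and $\Psi_j$ is a smooth function of $x$ and of the $Z_i$ and $\nabla Z_i$. By \eqref{Z} and \eqref{Zt},
\begin{equation}\label{databounds}
\begin{gathered}
\|\Psi_j\|_{H^2}+\|V_j\|_{H^1}\le C,\qquad\|\nabla\Psi_j\|_{L^\infty}+\|V_j\|_{L^\infty}\le CN,\\
\|\pt\Psi_j\|_{H^{-1/2}}+\|\pt V_j\|_{H^{-3/2}}\le C\|\pt X\|_{H^{1/2}} .
\end{gathered}
\end{equation}

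We extend these data by mollifying at the scale of the distance to the sheet. Let $\omega\in C_c^\infty(D_{1/8})$ be radial with integral one, and put
\[
\Theta_j(x,\tau)=\int(\Psi_j-\tau V_j)(x+\tau a)\,\omega(a)\,da,\qquad\psi^j(x,z)=\Theta_j(x,z-f_j(x)).
\]
In $Q$ we have $|z-f_j|\le4r$, so $\psi^j$ vanishes for $|x|\ge5r/2$. On the $j$-th sheet, $\psi^j=\Psi_j$ and $\partial_z\psi^j=-V_j$. Note that $\psi^0=0$.

\begin{lemma}\label{lem:ext}
With all norms taken over $Q$,
\[
\|\psi^j\|_{L^\infty}+\|\nabla\psi^j\|_{L^4}+\|\nabla^2\psi^j\|\le C,\qquad\|\nabla\psi^j\|_{L^\infty}\le CN,\qquad\|\pt\psi^j\|\le C\|\pt X\|_{H^{1/2}} .
\]
\end{lemma}

\begin{proof}
For fixed $\tau$, the first derivatives of $\Theta_j$ are convolutions of $\nabla\Psi_j$ and $V_j$ with kernels bounded in $L^1$. The second derivatives are such convolutions of $\nabla^2\Psi_j$ and $\nabla V_j$. Moreover, $|\Theta_j|\le\|\Psi_j\|_{L^\infty}+C\|V_j\|$. This gives the spatial bounds; the product $\partial_\tau\Theta_j\nabla^2f_j$ is estimated in $L^4\times L^4$.

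For the time derivative, note that $\int_{-4r}^{4r}\tau^{2l}|\hat\omega(\tau k)|^2d\tau\le C(1+|k|)^{-1-2l}$ for $l=0,1$. By Plancherel's theorem,
\[
\|\pt\Theta_j\|\le C\big(\|\pt\Psi_j\|_{H^{-1/2}}+\|\pt V_j\|_{H^{-3/2}}\big).
\]
The remaining term $\pt f_j\,\partial_\tau\Theta_j$ is again estimated in $L^4\times L^4$, using $H^{1/2}(\R^2)\subset L^4$.
\end{proof}

We now glue the extensions. Let $\chi(\xi)=3\xi^2-2\xi^3$ on $[0,1]$, extended by $0$ and $1$ to a $C^{1,1}$ function on $\R$. Let $\theta\in C_c^\infty(-3r,3r)$ equal one on $[-2r,2r]$. With $\xi_j=(z-f_j)/h_j$, define
\begin{equation}\label{test}
\psi=\theta(z)\Big(\psi^{j_0}+\sum_{j=j_0}^{K-1}\chi(\xi_j)(\psi^{j+1}-\psi^j)\Big),\qquad v_Q=(-\partial_z\psi,\ \dv_x\psi).
\end{equation}
Then $\psi\in H^2$ has compact support in $Q$ and vanishes outside $\Omega$. Hence $v_Q\in V_F$. On the $j$-th sheet, $\psi$ and $\psi^j$ agree to first order. Therefore the trace $\phi_Q=v_Q\circ X$ satisfies
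\begin{equation}\label{tracephi}
\phi_Q\circ Y_j=(V_j,\ \dv\Psi_j+V_j\cdot\nabla f_j),
\end{equation}
and it vanishes off the sheets. Our test pair is $v=\sum_Qv_Q$, $\phi=v\circ X$.

In the $j$-th gap we drop the index from $h,\xi,A,B,f,\nu$. There
\begin{equation}\label{gap}
\psi=(1-\chi(\xi))\psi^j+\chi(\xi)\psi^{j+1},\qquad\psi^{j+1}-\psi^j=A+\mathcal R ,
\end{equation}
where $\mathcal R=(\psi^{j+1}-\Psi_{j+1})-(\psi^j-\Psi_j)$. By Lemmas~\ref{lem:geom}(b) and \ref{lem:ext}, for $|x|<5r/2$,
\begin{equation}\label{AR}
|A|\le C|\nabla h|\le C(Nh)^{1/2},\qquad|\mathcal R|\le CNh,\qquad|\nabla A|+|\nabla\mathcal R|\le CN .
\end{equation}

\subsection{The viscous term}

\begin{lemma}\label{lem:visc}
The function $\cS$ is absolutely continuous in time, and
\[
\Big|(\nabla u,\nabla v)+6\frac{d\cS}{dt}\Big|\le CN^2J^{1/2}\|\nabla u\|+C\delta(X)^{-2}\|s\| .
\]
\end{lemma}

\begin{proof}
We write $\mathcal O$ for any term bounded by $CN^2J^{1/2}\|\nabla u\|$. By Lemma~\ref{lem:ext}, the part of a box outside the gaps contributes $\mathcal O$. Fix a gap $\mathcal G$. Since $\int_{\mathcal G}h^{-2}=\int h^{-1}dx\le CJ$, we have
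\[
N^2\int_{\mathcal G}\frac{|\nabla u|}{h}=\mathcal O .
\]
Let $\tilde u(x,\xi)=u(x,f+\xi h)$. Introduce the traces, the mean, and the Poiseuille part of $u$:
\[
u_j=\tilde u(\cdot,0),\qquad u_{j+1}=\tilde u(\cdot,1),\qquad\bar u=\int_0^1\tilde u\,d\xi,\qquad\Pi=\bar u-\tfrac12(u_j+u_{j+1}).
\]
Finally, let $w=\sigma_j\sigma_{j+1}$.

\emph{Step 1: the singular part of $\nabla v_Q$.} We have $\nabla\xi=h^{-1}(\nu-\xi(\nabla h,0))$ and $|\nabla^2\xi|\le C(Nh^{-1}+|\nabla h|h^{-2})$. Differentiate \eqref{gap} twice and use \eqref{AR}. This gives
\[
\big|\partial_k\partial_l\psi-\chi''(\xi)h^{-2}\nu_k\nu_lA\big|\le C\big(N^2h^{-1}+|\nabla^2\psi^j|+|\nabla^2\psi^{j+1}|\big).
\]
With the tangent vector $a=(A,\nabla f\cdot A)$, it follows that
\begin{equation}\label{step1}
\int_{\mathcal G}\nabla u:\nabla v_Q=-\int_{\mathcal G}\frac{\chi''(\xi)}{h^2}\,a\cdot(\nu\cdot\nabla)u+\mathcal O .
\end{equation}

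\emph{Step 2: tangential derivatives are harmless.} Let $T_k=\partial_k+\partial_kf\,\partial_z$ for $k=1,2$. Suppose that $m(x)$ is supported in $D_{2r}$, with $|m|\le C|\nabla h|$ and $|\nabla m|\le CN$. We claim that
\begin{equation}\label{step2}
\int_{\mathcal G}\chi''(\xi)h^{-2}\,m\,T_ku=\mathcal O .
\end{equation}
Indeed, $T_ku=\partial_k\tilde u-\xi\,\partial_kh\,\partial_zu$. The second term contributes $\mathcal O$ because $|\nabla h|^2\le CNh$. In the first we integrate by parts in $x_k$ and in $\xi$, using $\chi'(0)=\chi'(1)=0$:
\[
\iint\chi''\frac mh\,\partial_k\tilde u\,d\xi\,dx=\iint\partial_k\Big(\frac mh\Big)\chi'\,\partial_\xi\tilde u\,d\xi\,dx .
\]
This is $\mathcal O$, since $|\nabla(m/h)|\le CN/h$ and $\partial_\xi\tilde u\,d\xi=\partial_zu\,dz$.

\emph{Step 3: the flux through the gap.} We have $\nu\cdot\nabla=|\nu|^2\partial_z-\nabla f\cdot T$. Incompressibility reads $\partial_zu_3=\nabla f\cdot\partial_zu'-T\cdot u'$. By \eqref{step2}, we may therefore replace $a\cdot(\nu\cdot\nabla)u$ in \eqref{step1} by
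\[
BA\cdot\partial_zu'=w\,\nabla h\cdot\partial_zu' .
\]
Since $\chi''=6-12\xi$, we have $\int_0^1\chi''\partial_\xi\tilde u\,d\xi=12\Pi$. Thus
\begin{equation}\label{step3}
\int_{\mathcal G}\nabla u:\nabla v_Q=-12\int\frac{w\,\Pi'\cdot\nabla h}{h^2}\,dx+\mathcal O .
\end{equation}

\emph{Step 4: the derivative of the functional.} The densities lie in $L^\infty_tH^2$, with time derivatives in $L^2_tH^{-1/2}$. The function $h$ is bounded below, and $\pt h\in L^2_tH^{1/2}$. So $\int w/h$ may be differentiated by the product rule.

Suppose first that $s=0$, so that $W_j=u_j$. Integrating $\dv u=0$ across the gap and using \eqref{kin}, we find $\pt h+\dv(h\bar u')=0$. Hence
\[
\frac d{dt}\int\frac wh=\int\frac{\pt w-\bar u'\cdot\nabla w}h+2\int\frac{w\,\bar u'\cdot\nabla h}{h^2}.
\]
Insert $2\bar u=2\Pi+u_j+u_{j+1}$ in the last term, and integrate by parts:
\[
\frac d{dt}\int\frac wh=2\int\frac{w\,\Pi'\cdot\nabla h}{h^2}+\int\frac{\pt w+\dv(wu_j')+\dv(wu_{j+1}')-\bar u'\cdot\nabla w}h .
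\]
By the continuity equations in \eqref{kin}, all derivatives of the velocities cancel in the last numerator. It equals
\[
\sigma_j(u_j'-\bar u')\cdot\nabla\sigma_{j+1}+\sigma_{j+1}(u_{j+1}'-\bar u')\cdot\nabla\sigma_j .
\]
This is bounded by $CN\int_{f_j}^{f_{j+1}}|\partial_zu|\,dz$, so the last integral is $\mathcal O$.

In general, $W_j=u_j+s_j$, with $s_j=s\circ Y_j$ and $s_0=0$. This adds the term
\[
\int\sigma_js_j'\cdot\nabla\frac{\sigma_{j+1}}h+\sigma_{j+1}s_{j+1}'\cdot\nabla\frac{\sigma_j}h-\frac w{h^2}(s_{j+1}\cdot\nu_{j+1}-s_j\cdot\nu_j),
\]
which is bounded by $C\delta(X)^{-2}\|s\|$. Compare with \eqref{step3}, and sum over gaps and boxes.
\end{proof}

\subsection{The elastic term}

\begin{lemma}\label{lem:elastic}
If $\alpha=\alpha(R,K)$, and then $\eta$, are small enough, we have
\[
\|\phi\|_{H^1}\le C,\qquad\|\phi\|_{H^2}\le CG,\qquad-\langle DE(X),\phi\rangle\ge cG^2-C .
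\]
\end{lemma}

\begin{proof}
By \eqref{tracephi}, $\phi_Q\circ Y_j$ is affine in the $\nabla^2Z_i$, with coefficients that are smooth functions of $x$, $Z_i$ and $\nabla Z_i$. This gives the two norm bounds.

For functions on $D_{3r}$, write $a\approx a'$ if
\[
|a-a'|\le(C_0\alpha\zeta^2+C_Q\eta)\sum_{i=1}^K|\nabla^4Z_i|+\varrho,\qquad\text{with }\|\varrho\|\le CN .
\]
In the computations below, every term without a fourth derivative is at worst of the type $\nabla^2Z\,\nabla^3Z$ or $(\nabla^2Z)^3$. By \eqref{Z}, such terms can be put into $\varrho$. So can the derivatives of $f_0$.

In \eqref{data}, the factors $\zeta\circ Y_i$ and $\det\nabla Y_i$ are within $C_Q\eta$ of $\zeta$ and $1$. Also $|B_j^{-1}-I|+|\nabla h_j|\le C_0\alpha$. If three derivatives of $A_j$ fall on a determinant or on $B_j^{-1}$, the small factor $\nabla h_j$ remains. Hence $\nabla^3A_j\approx\zeta^2\nabla^4h_j$. Summing over the gaps below the $j$-th sheet, we obtain the first of the relations
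\[
\nabla^2\dv\Psi_j\approx\zeta^2\nabla^2\Delta_xf_j,\qquad\nabla^2V_j\approx-\zeta^2\nabla^2\Delta_xY_j,\qquad\nabla^2(V_j\cdot\nabla f_j)\approx0 .
\]
The other two are immediate.

Now differentiate $X'\circ Y_j=\mathrm{id}$ and $X_3\circ Y_j=f_j$ four times. We find that $|\nabla^4Z_j|$ and $|\nabla_y^4X|\circ Y_j$ are comparable, with a constant $C_0$ and modulo $\varrho$. We also find that
\[
\zeta^2(\nabla_y^4X)\circ Y_j\approx\zeta^2(-\nabla^4Y_j,\nabla^4f_j).
\]
With $\Delta_y$ the flat Laplacian of the chart, \eqref{tracephi} now gives
\begin{equation}\label{top}
(\nabla_y^2\phi_Q)\circ Y_j\approx(\zeta^2\nabla_y^2\Delta_yX)\circ Y_j .
\end{equation}

We have $-\langle DE_0(X),\phi_Q\rangle=(\Delta^2X,\Delta\phi_Q)$. In the chart, the metric $g$ of $M$ is smooth, and its ellipticity constants depend only on $R$. By \eqref{top}, the leading part of this product on $O_j$ is
\[
\int\zeta^2g^{ab}g^{cd}g^{ef}\,\partial_{abcd}X\cdot\partial_{efkk}X\,\sqrt{\det g}\,dy .
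\]
Exchanging one derivative between the two factors, by two integrations by parts, costs at most $C\|X\|_{H^3}\|X\|_{H^4}$. This is valid for $X\in H^4$ by density. Two exchanges turn the product into $\partial_{acek}X\cdot\partial_{bdfk}X$. So the integral is at least $c_0\int\zeta^2|\nabla_y^4X|^2dy-CG$.

We estimate the error in \eqref{top} by the Cauchy--Schwarz inequality, and obtain
\[
-\langle DE_0(X),\phi_Q\rangle\ge(c_0-C_0\alpha)\sum_{j=1}^K\int_{O_j}\zeta^2|\nabla_y^4X|^2dy-C_Q\eta\,G^2-CNG .
\]
Choose $\alpha\le c_0/(2C_0)$. This choice precedes that of the size of the box.

The sets $O_j\cap\{\zeta=1\}$, taken over all boxes, cover $M$. Up to terms of lower order, $|\nabla^4_yX|$ is comparable to the norm of the fourth covariant derivative, with constants depending only on $R$. Summation therefore gives the lower bound
\[
\Big(c_0-\eta\sum_QC_Q\Big)G^2-CNG ,
\]
with a new $c_0$. Choose $\eta$ so that the bracket is positive. Finally, $NG\le CG^{9/8}$, and $|\langle DE_1(X),\phi\rangle|\le CG$ by Assumption~\ref{A1}.
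\end{proof}

\subsection{The inertial terms}

\begin{lemma}\label{lem:inertia}
The test pair satisfies
\begin{gather*}
\|v\|\le CJ^{1/2},\qquad|(u\cdot\nabla u,v)|\le CN\|u\|^{1/2}\|\nabla u\|^{3/2},\\
\|\pt v\|_{V_F'}\le C\|\pt X\|_{H^{1/2}},\qquad\|\pt\phi\|_{H^{-1}}\le C\|\pt X\|_{H^1}.
\end{gather*}
\end{lemma}

\begin{proof}
In a gap, $|v_Q|\le C(|\nabla\psi^j|+|\nabla\psi^{j+1}|+h^{-1})$, because the $\psi^j$ are bounded. This gives the first estimate.

By \eqref{AR}, $|v_Q|\le CNh^{-1/2}$ in a gap, and $|v_Q|\le CN$ outside the gaps. So $\int|v_Q|^2dz\le CN^2$ for every $x$. Combined with $\int\sup_z|u|^2dx\le2\|u\|\|\partial_zu\|$, this gives the second estimate.

For $\tilde v\in V_F$ we have $\langle\pt v_Q,\tilde v\rangle=(\pt\psi,\partial_z\tilde v'-\nabla_x\tilde v_3)$. It thus suffices to bound $\|\pt\psi\|$. By Lemma~\ref{lem:ext}, only the terms $\chi'(\xi)\,\pt\xi\,(A+\mathcal R)$ remain. In a gap, $|\pt\xi|\le h^{-1}(|\pt f_j|+|\pt f_{j+1}|)$, and
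\[
\frac{|A|^2+|\mathcal R|^2}h\le\lambda(x):=C\frac{|\nabla h|^2}h+C\int_{f_j}^{f_{j+1}}\big(|\partial_z\psi^j|^2+|\partial_z\psi^{j+1}|^2\big)\,dz .
\]
By Lemmas~\ref{lem:geom}(b) and \ref{lem:ext}, $\lambda$ is bounded in $L^2(D_{5r/2})$. Hence
\[
\int_{\mathcal G}|\pt\xi|^2|A+\mathcal R|^2\le C\big(\|\pt f_j\|_{L^4}^2+\|\pt f_{j+1}\|_{L^4}^2\big)\le C\|\pt X\|_{H^{1/2}}^2 .
\]

For the last estimate, let $\phi_j=\phi_Q\circ Y_j$. Then $(\pt\phi_Q)\circ Y_j=\pt\phi_j+W_j'\cdot\nabla\phi_j$. The leading term of $\pt\phi_j$ is $\nabla^2\pt Z\in H^{-1}$, multiplied by a coefficient in $H^2$. The other terms are at worst $\nabla^2Z\,\nabla\pt Z$ and $W_j'\cdot\nabla\phi_j$. They are products of an $L^4$ function and an $L^2$ function, so they lie in $L^{4/3}\subset H^{-1}$. Now use \eqref{Zt}. The change of variables $Y_j$ preserves $H^{-1}$, since its Jacobian is in $H^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dist}}\label{sec:end}
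For a given solution the gaps are bounded below. So Step 1 of Lemma~\ref{lem:visc} and \eqref{Z} give $v\in L^4_tV_F$. Also $\pt v\in L^2_tV_F'$ and $\phi\in L^2_tH^2$. If $\rho_S>0$, then $\pt\phi\in L^2_tH^{-1}$.

Hence $v$ and $\phi$ may be used in \eqref{F} and \eqref{S}. The product rules for $\rho_F(u,v)$ and $\rho_S(\pt X,\phi)$ follow by mollification in time. When we add the two equations, the force $F$ cancels:
\begin{multline*}
\frac d{dt}\big[\rho_F(u,v)+\rho_S(\pt X,\phi)\big]+(\nabla u,\nabla v)+\langle DE(X),\phi\rangle\\
=\rho_F\langle\pt v,u\rangle-\rho_F(u\cdot\nabla u,v)+\rho_S\langle\pt\phi,\pt X\rangle-\gamma(\nabla\pt X,\nabla\phi)+(b,v).
\end{multline*}
Set
\[
\Lambda=6\cS-\rho_F(u,v)-\rho_S(\pt X,\phi)+C_1 .
\]
The two inertial terms are at most $CJ^{1/2}$. So, if $C_1$ is large, Lemma~\ref{lem:geom}(a) gives $cJ\le\Lambda\le CJ$. Lemmas~\ref{lem:visc}--\ref{lem:inertia} yield
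\[
\frac{d\Lambda}{dt}+cG^2\le C\big(N^2J^{1/2}\mathcal D^{1/2}+N\mathcal D^{3/4}+\mathcal DJ\big)+C\delta(X)^{-2}\|s\| .
\]
The first two terms on the right are at most $C(N^4+\mathcal DJ)$, and $N^4\le CG$. Therefore
\begin{equation}\label{gronwall}
\frac{d\Lambda}{dt}+\frac c2G^2\le C\mathcal D\Lambda+C\delta(X)^{-2}\|s\| .
\end{equation}

It remains to remove the localization. Cover the compact set $\mathcal C_R$ by finitely many $C^1$ balls with centers $X^*$ and radii $\eta(X^*)/2$. All constants above, including that of Lemma~\ref{lem:geom}(c), can now be chosen to depend only on $R$. By interpolation,
\[
\|X(t)-X(t')\|_{C^1}\le C\|X(t)-X(t')\|^{1/6}\le C\Big|\int_{t'}^t\mathcal D\Big|^{1/6}.
\]
So there is $c_1=c_1(R)>0$ such that $X(t)$ stays in one of the sets $\mathcal U$ on every interval $I=[t_1,t_2]$ with $\int_I\mathcal D\le c_1$. On such an interval, \eqref{gronwall} gives
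\[
\sup_IJ+\int_IG^2\le C\Big(J(X(t_1))+\int_I\delta(X)^{-2}\|s\|\Big).
\]
At most $1+c_1^{-1}\int_0^t\mathcal D$ such intervals cover $[0,t]$. Iteration gives \eqref{dist}. \qed

\begin{remark}
Assumption~\ref{A2} was not used in this section. When it holds and $s=0$, the energy inequality bounds $\int\mathcal D$, and so no classical solution reaches contact in finite time. For an undamped shell with mass, the theorem shows that contact at time $T$ requires $\int_0^T\|\nabla\pt X\|^2=\infty$.
\end{remark}

\section{The limiting problem and the main results}

\subsection{Passing to the limit}
Let $\rho_F>0$, fix $T$, and let $R=R(T)$. Consider the solutions of Proposition~\ref{prop:approx}. By the energy inequality, \eqref{trace} and Assumption~\ref{A2},
\[
\int_0^T\mathcal D\le\mathcal D_T,\qquad\int_0^T\|s_\eps\|^2_{H^{1/2}}\le C_T\,\eps ,
\]
with constants independent of $\eps$.

\medskip\noindent\textbf{The approximate shells do not touch.}
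With $C$ from Theorem~\ref{thm:dist}, set
\[
J_T=Ce^{C\mathcal D_T}(J(X_0)+1),\qquad\delta_T=\exp(-CJ_T^2)\le\delta(X_0).
\]
Let $T_\eps\le T$ be the largest time up to which $X_\eps(t)$ maps into $\Omega$ with $\delta(X_\eps(t))\ge\delta_T/2$. For small $\eps$,
\[
\int_0^{T_\eps}\delta(X_\eps)^{-2}\|s_\eps\|\le4\delta_T^{-2}(TC_T\eps)^{1/2}\le1 .
\]
Theorem~\ref{thm:dist} then gives $\delta(X_\eps)\ge\delta_T$ on $[0,T_\eps]$. By continuity, $T_\eps=T$. Thus
\begin{equation}\label{unif}
\delta(X_\eps(t))\ge\delta_T\quad\text{on }[0,T],\qquad\int_0^T\|X_\eps\|_{H^4}^2\le J_T .
\end{equation}

\medskip\noindent\textbf{Convergence of the structure.}
We pass to a subsequence, the same for all $T$ by a diagonal argument. Then $u_\eps\rightharpoonup u$ in $L^2(0,T;V_F)$. By \eqref{unif} and the Aubin--Lions lemma,
\[
X_\eps\to X\quad\text{in }L^2(0,T;H^3)\cap C([0,T];C^1).
\]
The limit satisfies \eqref{unif}, and $X(t)\in\K$.

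For a smooth $\phi$ on $[0,T]\times M$, the functionals $v\mapsto(v\circ X_\eps(t),\phi(t))$ converge for smooth $v$. By \eqref{trace} they are bounded with respect to the $H^{3/4}$ norm, in which $V_F$ embeds compactly. So they converge in $L^2(0,T;V_F')$. Hence $u_\eps\circ X_\eps\rightharpoonup u\circ X$. Since $s_\eps\to0$, we obtain $\pt X=u\circ X$.

\medskip\noindent\textbf{Strong convergence of the velocities.}
We adapt the argument used for fluids of variable density \cite{Lions}. Define the total momentum $m_\eps(t)\in V_F'$ by
\[
\langle m_\eps,v\rangle=\rho_F(u_\eps,v)+\rho_S(\pt X_\eps,v\circ X_\eps).
\]
By \eqref{trace}, $|\langle m_\eps,v\rangle|\le C\|v\|_{H^{3/4}}$. So the values of $m_\eps$ lie in a fixed compact subset of $V_F'$.

Add \eqref{F}, tested with a smooth solenoidal $v$, to \eqref{S}, tested with $v\circ X_\eps$. The force $F_\eps$ cancels, and $(u_\eps,X_\eps)$ satisfies \eqref{weak}. For time-independent $v$, this identity bounds $\frac d{dt}\langle m_\eps,v\rangle$ in $L^2(0,T)$.

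By the Arzel\`a--Ascoli theorem, $m_\eps$ converges in $C([0,T];V_F')$. Its limit is the momentum $m$ of $(u,X)$. Therefore $\int_0^T\langle m_\eps,u_\eps\rangle\to\int_0^T\langle m,u\rangle$. Since $u_\eps\circ X_\eps=\pt X_\eps-s_\eps$, this means that
\[
\int_0^T\rho_F\|u_\eps\|^2+\rho_S\|\pt X_\eps\|^2\longrightarrow\int_0^T\rho_F\|u\|^2+\rho_S\|\pt X\|^2 .
\]
Hence $u_\eps$ and $\rho_S\pt X_\eps$ converge strongly in $L^2_tL^2$.

\medskip\noindent\textbf{The limit equation.}
We can now pass to the limit in \eqref{weak}. The quadratic terms are $(u_\eps\otimes u_\eps,\nabla v)$ and $\rho_S(\pt X_\eps,(\nabla v\circ X_\eps)\pt X_\eps)$, and they converge by the last step. The elastic term converges because $v\circ X_\eps\to v\circ X$ in $L^2(0,T;H^3)$ and $DE(X_\eps)\to DE(X)$ in $L^2(0,T;H^{-3})$. The remaining terms converge by weak convergence. The energy inequality follows by lower semicontinuity.

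If $b=0$, then $R$ does not depend on $T$, and $\mathcal D_T\le C(1+T)$. Combining \eqref{unif} with \eqref{locinj}, we have proved the following result.

\begin{theorem}[Main result]\label{thm:main}
Let $\rho_F>0$, and let Assumptions~\ref{A1} and \ref{A2} hold. Let $X_0\in H^3$ be any embedding of $M$ into $\Omega$. Let $u_0\in H_F$, $X_1\in L^2(M)$ and $b\in L^2_{loc}([0,\infty);L^2(\Omega))$.

Then the Main Problem has a global weak solution. It satisfies \eqref{energy} for a.e.\ $t$, and $X\in L^2_{loc}([0,\infty);H^4)$. For every $T$ there is $c_T>0$ such that, for all $t\le T$ and $y,y'\in M$,
\begin{equation}\label{nocontact}
|X(t,y)-X(t,y')|\ge c_T\min\{1,d(y,y')\},\qquad\dist(X(t,y),\partial\Omega)\ge c_T .
\end{equation}
If $b=0$, one can take $c_T=\exp(-Ce^{CT})$, with $C$ independent of $T$.
\end{theorem}

\subsection{The Stokes regime}
Now let $\rho_F=\rho_S=\gamma=0$ and $E_1=E_K$, and let $b\in C^\infty(\overline\Omega)$ be independent of time. Let $u_b$ be the Stokes flow in $\Omega$ driven by $b$.

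For a $C^1$ embedding $X$ into $\Omega$, let $T_X:V_F\to H^{1/2}$ be the trace map $v\mapsto v\circ X$. Give $V_F$ the product $(\nabla\cdot,\nabla\cdot)$, and set
\[
S(X)=T_XT_X^*:H^{-1/2}\to H^{1/2}.
\]
Thus $S(X)F$ is the trace of the Stokes flow driven by the surface force $F$. The Main Problem becomes
\begin{equation}\label{stokes}
\pt X=-S(X)DE(X)+u_b\circ X,\qquad X(0)=X_0 .
\end{equation}
Let $L=1+(-\Delta)^3$.

\begin{lemma}\label{lem:S}
The operator $S(X)$ depends analytically on $X\in C^1$. The operator $S(X)+L^{-1}$ is a symmetric, coercive isomorphism from $H^{-1/2}$ onto $H^{1/2}$.
\end{lemma}

\begin{proof}
Fix an embedding $\bar X$. Using local graphs, choose a bounded linear map $\mathcal L$ from $C^1(M)$ to Lipschitz fields with support in a fixed compact subset of $\Omega$, such that $(\mathcal L\phi)\circ\bar X=\phi$. For $X$ near $\bar X$, the map $\Phi=\mathrm{id}+\mathcal L(X-\bar X)$ is a bi-Lipschitz self-map of $\Omega$, and $\Phi\circ\bar X=X$.

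Pull back by $\Phi$ the weak velocity-pressure form of the Stokes problem, posed on $H^1_0\times L^2/\R$. Its coefficients are analytic functions of $\nabla\Phi\in L^\infty$, and its right-hand side $v\mapsto\langle F,v\circ\bar X\rangle$ does not depend on $X$. At $\Phi=\mathrm{id}$ the problem is uniquely solvable. This proves analyticity.

Each component of $\Omega\setminus X(M)$ is a Lipschitz domain. On such a domain, $H^{1/2}$ boundary data with zero total flux have a solenoidal $H^1$ extension \cite[Section III.3]{Galdi}. So the range of $T_X$ contains all data with zero flux through each component of $X(M)$. It therefore has finite codimension and is closed.

It follows that $S(X)$ is a nonnegative symmetric Fredholm operator. Adding the positive compact operator $L^{-1}$ makes it injective, and hence invertible and coercive.
\end{proof}

We use the following theorem of Cl\'ement and Li; see \cite[Theorem 5.1.1]{PS}. Let $\mathsf X_1\subset\mathsf X_0$ be densely embedded Hilbert spaces, and let $U$ be open in $(\mathsf X_0,\mathsf X_1)_{1/2,2}$. Let $\mathsf A:U\to\mathcal L(\mathsf X_1,\mathsf X_0)$ and $\mathsf P:U\to\mathsf X_0$ be locally Lipschitz. Suppose that each $-\mathsf A(X)$, with domain $\mathsf X_1$, generates an analytic semigroup; in Hilbert spaces this implies maximal $L^2$ regularity. Then, for $X_0\in U$ and some $T>0$, the problem
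\[
\pt X+\mathsf A(X)X=\mathsf P(X),\qquad X(0)=X_0,
\]
has a unique solution in $\mathbb E_T=H^1(0,T;\mathsf X_0)\cap L^2(0,T;\mathsf X_1)$. It depends continuously on $X_0$.

\begin{theorem}[Global regularity]\label{thm:stokes}
For every embedding $X_0\in H^3$ of $M$ into $\Omega$, problem \eqref{stokes} has a unique solution
\[
X\in H^1_{loc}([0,\infty);H^{1/2})\cap L^2_{loc}([0,\infty);H^{11/2})\subset C([0,\infty);H^3)
\]
with values in the embeddings into $\Omega$. It depends continuously on $X_0$, satisfies \eqref{nocontact}, and belongs to $C^\infty((0,\infty)\times M)$.
\end{theorem}

\begin{proof}
\emph{Local solution.} Take $\mathsf X_0=H^{1/2}$ and $\mathsf X_1=H^{11/2}$. The trace space is $H^3$, and we let $U$ be the set of embeddings into $\Omega$. Write
\[
DE(X)=LX+\mathsf B(X)X+\mathsf C(X).
\]
Here $\mathsf B(X)$ is a fourth-order operator whose coefficients are smooth functions of $y$ and $\nabla X$. The remainder $\mathsf C(X)$ is at worst of the type $\nabla^2X\,\nabla^3X$ or $(\nabla^2X)^3$. It is thus a smooth map from $U$ to $L^{4/3}\subset H^{-1/2}$. Set
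\[
\mathsf A(X)=S(X)(L+\mathsf B(X)),\qquad\mathsf P(X)=u_b\circ X-S(X)\mathsf C(X).
\]
Both maps are smooth. By Lemma~\ref{lem:S}, $(S+L^{-1})L$ is positive and self-adjoint on $H^{1/2}$ for the equivalent product $\langle(S+L^{-1})^{-1}\cdot,\cdot\rangle$, with domain $H^{11/2}$. It differs from $\mathsf A(X)$ by an operator bounded from $H^4$ to $H^{1/2}$, which is of lower order. Hence the quoted theorem applies. Let $T^*$ be the maximal time of existence.

\emph{Continuation.} Suppose that $T^*<\infty$. Let $u$ be the Stokes flow driven by $b$ and $F=-DE(X)$. Then
\[
\frac d{dt}E(X)=-\|\nabla u\|^2+(b,u).
\]
So $(u,X,F)$ is a relaxed solution with $s=0$ on every $[0,T]$ with $T<T^*$. Its level and $\int\mathcal D$ are bounded independently of $T$.

By Theorem~\ref{thm:dist}, $X\in L^2(0,T^*;H^4)$, and $\delta(X(t))$ is bounded below. So $X(t)$ stays in a $C^1$-compact set of embeddings into $\Omega$. On this set the coercivity in Lemma~\ref{lem:S} is uniform. Hence
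\[
\|F\|_{H^{-1/2}}^2\le C\langle F,S(X)F\rangle+C\|F\|^2_{H^{-3}}\le C\|\nabla(u-u_b)\|^2+C .
\]
Also $\|X\|_{H^{11/2}}\le C(1+\|F\|_{H^{-1/2}}+\|X\|_{H^4})$. Thus $X\in\mathbb E_{T^*}$, and $X(t)$ has a limit in $U$ as $t\to T^*$. The solution can then be continued, which is a contradiction. The bound \eqref{nocontact} follows from Theorem~\ref{thm:dist}.

\emph{Smoothness.} We use Angenent's parameter trick \cite{A}. Let the smooth vector fields $e_1,\dots,e_k$ span $TM$. For $a\in\R^k$, let $\kappa_a$ be the time-one flow of $e_a=\sum a_ie_i$. For $(\lambda,a)$ near $(1,0)$, the function $\tilde X(t)=X(\lambda t)\circ\kappa_{ta}$ solves
\[
\pt\tilde X-e_a\tilde X+\lambda S(\tilde X)DE^{ta}(\tilde X)-\lambda\,u_b\circ\tilde X=0,\qquad\tilde X(0)=X_0 ,
\]
where $E^a(\tilde X)=E(\tilde X\circ\kappa_a^{-1})$. The functional $E^a$ has the same form as $E$, with coefficients smooth in $(a,y)$. So the left-hand side is a smooth function of $(\lambda,a,\tilde X)$, with $\tilde X\in\mathbb E_T$, and it takes values in $L^2(0,T;H^{1/2})$.

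Its derivative in $\tilde X$ at $(1,0,X)$ is $\pt+\mathsf A(X(t))$ plus an element of $L^2(0,T;\mathcal L(H^3,H^{1/2}))$. By maximal regularity on short subintervals, this derivative is invertible on functions vanishing at $t=0$. The function $\tilde X\in\mathbb E_T$ depends continuously on $(\lambda,a)$. By the implicit function theorem it depends smoothly on $(\lambda,a)$.

Differentiating at $(1,0)$ gives $t^{l+n}\pt^le_i^nX\in C([0,T];H^3)$ for all $l,n,i$. The operators $\sum_ie_i^{2n}$ are elliptic, so $X$ is smooth for $t>0$.
\end{proof}

\section{Conclusions}

For immersed tripolar shells, the Lipschitz and subgraph hypotheses of \cite{CGM} can be dropped, and no collision time takes their place. Weak solutions exist for all time and all finite energy data, and they remain embedded. Without inertia and mesh, the solution is unique and smooth.

Two questions remain open here. The first is whether a shell with mass needs damping, which we used to control $\rho_S\|\nabla\pt X\|^2$; for a graph in two dimensions it does not \cite{Liu}. The second concerns energies below $H^3$. There a bound on $\int h^{-1}$ no longer excludes contact, as the example $h=|x|^\beta$ with $\beta$ slightly less than $2$ shows.

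\end{document}
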